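\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shB}{\mathcal{B}}
\newcommand{\shF}{\mathcal{F}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\shS}{\mathcal{S}}
\newcommand{\fom}{\mathfrak{m}}
\newcommand{\fop}{\mathfrak{p}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
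\DeclareMathOperator{\Tor}{Tor}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Tight closure and plus closure]
{Tight closure and plus closure in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that tight closure equals plus closure for all ideals in an excellent two-dimensional domain whose closed points have residue fields algebraic over $\FF_p$. No grading is needed. For every $p$, the equality fails in dimension two over all other fields of characteristic $p$, and in dimension three over finite fields. It fails even when all ideals are plus closed: we construct a three-dimensional graded splinter which is not weakly $F$-regular.
\end{abstract}

\maketitle

\noindent
Mathematics Subject Classification (2020): 13A35; 13B22; 14G17; 14J26

\section*{Introduction}

Let $I$ be an ideal in a Noetherian domain $R$ of characteristic $p>0$. An element $f$ lies in the tight closure $I^*$ if there is a $z\neq 0$ with $zf^q\in I^{[q]}$ for all $q=p^e$. It lies in the plus closure $I^+$ if $f\in IS$ for a finite extension domain $S$. One always has $I^+\subseteq I^*$, and Hochster \cite{hochster} asked whether the two ideals are equal. An important special case, going back to \cite{hhsplitting}, concerns splinters, the rings which are direct summands of all their finite extensions. In a splinter $I^+=I$ for every $I$, so the question becomes whether a splinter is weakly $F$-regular, that is, whether $I^*=I$ for every $I$.

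Smith \cite{smith} proved $I^*=I^+$ for parameter ideals. Brenner \cite[Theorem 4.2]{brenner} proved it for homogeneous ideals in two-dimensional graded domains of finite type over $\Fbar$. For standard-graded rings of this kind, Dietz \cite{dietz} added the non-homogeneous $R_+$-primary ideals and the corresponding modules. In the other direction, Brenner and Monsky \cite{brennermonsky} found a two-dimensional counterexample over $\overline{\FF}_2(t)$. They explicitly left open whether equality always holds for algebras of finite type over a finite field. Splinters are known to be $F$-regular if they are $\mathbb{Q}$-Gorenstein \cite{singh} or have finitely generated anticanonical algebra \cite{cems}. For the projective version of the splinter question see \cite[Section 6]{bmpstww}, \cite{krahvial} and \cite[Remark 7.2]{vial}.

In this paper we remove the grading from Brenner's theorem, for the ring as well as for the ideal. We show that \emph{tight closure equals plus closure, for all ideals and all finitely generated modules, in every excellent two-dimensional domain whose closed points have residue fields algebraic over $\FF_p$} (Theorem \ref{dimtwo}). We then show that neither the dimension nor the field can be enlarged. \emph{The identity $I^*=I^+$ holds in all $d$-dimensional domains of finite type over a field $K$ of characteristic $p$ if and only if $d\leq 1$, or $d=2$ and $K$ is algebraic over $\FF_p$} (Theorem \ref{classification}). In particular the question of Brenner and Monsky has a negative answer. Finally we settle the splinter question. \emph{For every $p$ there is a three-dimensional standard-graded splinter over $\FF_p(t)$ which is not weakly $F$-regular} (Theorem \ref{notfregular}). It yields a four-dimensional example of finite type over $\FF_p$.

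The positive result keeps Brenner's idea of combining finiteness over a finite field with the theorem of Lange and Stuhler \cite{langestuhler}. We apply it on the punctured spectrum instead of a projective curve. There the bundles of a given rank are finite in number without any stability condition, and so slopes are not needed. The three-dimensional counterexample over finite fields starts from a nef curve of Totaro \cite{totaro} of which no multiple moves. The splinter is a cone over the blow-up of the plane in nine points of a nodal cubic. We show that a non-split finite extension would trivialize an \'etale covering of the cubic, and we exclude this by a connectedness theorem.

Section \ref{pre} fixes notation and gives a reduction to modules of finite length. Sections \ref{periodic}, \ref{free} and \ref{cone} contain the three geometric arguments. They are independent of each other and do not use tight closure. Section \ref{closure} draws the conclusions for the two closure operations.

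\section{Preliminaries}
\label{pre}

All rings have characteristic $p$, the letter $q$ stands for $p^e$, and $F$ is the absolute Frobenius. A finite cover of an integral scheme is a finite surjective morphism from an integral scheme. For a Noetherian domain $R$ let $R^+$ be its integral closure in an algebraic closure of the quotient field $Q(R)$.

Let $M$ be a finitely generated $R$-module and $u\in M$. Then $u\in 0^*_M$ means that for some $z\neq0$ we have $z\otimes u=0$ in $F^{e*}M$ for all $e$, and $u\in 0^+_M$ means that $u\otimes 1=0$ in $M\otimes R^+$. The closures $N^+_M\subseteq N^*_M$ of a submodule are defined by passing to $M/N$. Membership in $0^*$ is preserved by module homomorphisms and by base change to Noetherian extension domains. Over a regular ring $0^*_M=0$. We use the following two theorems of Hochster and Huneke \cite{hhbig} and of Smith \cite{smith}.

\begin{theorem}
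\label{known}
Let $(R,\fom)$ be an excellent local domain of dimension $d$.
\begin{enumerate}
\item $R^+$ is a big Cohen-Macaulay algebra. In particular $H^i_\fom(R^+)=0$ for $i<d$, and $R^+$ is flat if $R$ is regular.
\item If $I$ is generated by a system of parameters, then $I^*=I^+$.
\end{enumerate}
\end{theorem}

We also use the Artin-Schreier sequence of a scheme $X$,
\begin{equation}
\label{as}
\Gamma(X,\O)\xrightarrow{F-1}\Gamma(X,\O)\to H^1_{\text{\'et}}(X,\ZZ/p)\to H^1(X,\O)\xrightarrow{F-1}H^1(X,\O)\,.
\end{equation}
By Hensel's lemma the first map is surjective if $\Gamma(X,\O)$ is finite over a complete local ring with algebraically closed residue field.

\begin{lemma}
\label{finitelength}
Let $(R,\fom)$ be an excellent local domain of dimension $d\geq1$ with regular punctured spectrum. Let $M$ be finitely generated and $u\in 0^*_M\setminus 0^+_M$. Then for some $n$ the image of $u$ in $M/\fom^nM$ is not in the plus closure of $0$.
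\end{lemma}

\begin{proof}
By Theorem \ref{known}(i) the algebra $R^+$ is flat on the punctured spectrum. Hence the modules $\Tor_i(M,R^+)$, $i>0$, are supported at $\fom$, and
$$H^0_\fom(M\otimes R^+)=H^0\big(\mathbf{R}\Gamma_\fom(M\otimes^{\mathbf L}R^+)\big)=\Tor_d(M,H^d_\fom(R^+))\,.$$
The $(d-1)$-st syzygy module $\Omega$ of $M$ is locally free on the punctured spectrum, so a power of $\fom$ annihilates the functor $\Tor_1(\Omega,-)=\Tor_d(M,-)$. Thus a power of $\fom$ annihilates $H^0_\fom(M\otimes R^+)$.

We argue by induction on $\dim M$, the case of dimension $0$ being trivial. Choose $x\in\fom$ outside the non-maximal associated primes of $M$ and such that $xH^0_\fom(M\otimes R^+)=0$. Suppose that $u\otimes1=xv$ in $M\otimes R^+$. At a prime $\fop\neq\fom$ the element $u$ vanishes, because $R_\fop$ is regular, and $x$ acts injectively on $(M\otimes R^+)_\fop$, by flatness. So $v\in H^0_\fom(M\otimes R^+)$ and $u\otimes 1=0$, a contradiction. Therefore the image of $u$ in $M/xM$ lies in $0^*\setminus 0^+$, and the induction hypothesis applies.
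\end{proof}

\section{Frobenius periodicity on a punctured spectrum}
\label{periodic}

In this section $(A,\fom)$ is a complete normal local domain of dimension two and $U=\Spec A\setminus\{\fom\}$. Taking global sections identifies the locally free sheaves on $U$ with the maximal Cohen-Macaulay $A$-modules. The following proposition is a consequence of the well-known lifting argument of Maranda, Dieterich and Yoshino, which we recall.

\begin{proposition}
\label{finitemany}
If the residue field of $A$ is finite, then there are only finitely many isomorphism classes of locally free sheaves of rank $r$ on $U$. Hence every locally free sheaf $\shS$ on $U$ satisfies $F^{e*}\shS\cong F^{e'*}\shS$ for some $e'>e$.
\end{proposition}

\begin{proof}
A complete Cohen-Macaulay isolated singularity with a perfect coefficient field has a system of parameters which annihilates $\Ext^1(M,W)$ for all maximal Cohen-Macaulay $M$ and all finitely generated $W$; see \cite[Chapter 6]{yoshino} or \cite[Chapter 15]{lw}. Let $x,y$ be such parameters for $A$. If $w\in\{x,y\}$ is a non-zero divisor on $W$ and $\varphi:M\to W/w^2W$ is any map, then the induced map $M\to W/wW$ lifts to $W$. Indeed, its obstruction in $\Ext^1(M,W)$ is $w$ times that of $\varphi$.

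Let $M$ and $N$ be maximal Cohen-Macaulay of rank $r$ and isomorphic modulo $(x^2,y^2)$. Apply the lifting first with $W=N/x^2N$, $w=y$, and then with $W=N$, $w=x$. We obtain a map $M\to N$ which is surjective modulo $(x,y)$. It is surjective by Nakayama's lemma, and injective because $M$ is torsion free and the ranks agree. So $M$ is determined by $M/(x^2,y^2)M$. This is a module of length $r\cdot\ell(A/(x^2,y^2))$ over the finite ring $A/(x^2,y^2)$, and there are only finitely many of those.
\end{proof}

\begin{theorem}
\label{finitepd}
Suppose that $A$ has residue field $\Fbar$, and let $M$ be an $A$-module of finite length. Then there is a finite normal extension domain $B$ such that $M\otimes_AB$ has a free resolution
$$0\lra B^r\lra B^n\lra B^m\lra M\otimes_AB\lra0\,.$$
\end{theorem}

\begin{proof}
Being an isolated singularity, $A$ is the completed local ring of a closed point on a scheme of finite type over $\Fbar$ \cite[Theorem 3.8]{artin}. The scheme and the point are defined over a finite field $k_0$. Let $(A_0,\fom_0)$ be the completed local ring of this model. Then $A_0\to A$ is faithfully flat and $A/\fom^j=(A_0/\fom_0^j)\otimes_{k_0}\Fbar$ for all $j$. So $A_0$ is normal of dimension two, and after enlarging $k_0$ the module $M$ comes from an $A_0$-module of finite length. A presentation of the latter gives an exact sequence
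$$0\lra\shS\lra\O_U^n\lra\O_U^m\lra0$$
of locally free sheaves, which is defined over $A_0$. By Proposition \ref{finitemany} there are $e\ge0$ and $h>0$ such that $\shF=F^{e*}\shS$ admits an isomorphism $\theta:F^{h*}\shF\to\shF$.

As in \cite[Satz 1.4]{langestuhler}, $\shF$ becomes trivial on a finite \'etale cover $U'\to U$. Namely, the scheme of bases $v$ of $\shF$ with $\theta(F^{h*}v)=v$ is locally a pull-back of the Lang map of $\mathrm{GL}_r$, and we take a component of it. Let $B'$ be the normalization of $A$ in the function field of $U'$ and put $B=(B')^{1/p^e}$. This is finite over $A$, and $\shS$ is trivial on the punctured spectrum of $B$. Since $B$ is normal, the kernel of $B^n\to B^m$ is the module of global sections of this trivial sheaf, and so it is free.
\end{proof}

\section{Cohomology classes which survive on all finite covers}
\label{free}

Let $X$ be a normal variety over an algebraically closed field $k$, let $\shL$ be an invertible sheaf and $c\in H^1(X,\shL)$. We call $c$ \emph{free} if there is no $e\geq 0$ and no relation
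\begin{equation}
\label{relation}
F^{e*}(c)+\sum_{i<e}a_iF^{i*}(c)=0\,,\qquad a_i\in H^0(X,\shL^{p^e-p^i})\,.
\end{equation}
Relations of this kind are used in \cite{hhbig} and \cite{hl} to annihilate cohomology on finite covers. We need a converse.

\begin{lemma}
\label{converse}
A free class does not vanish on any finite cover of $X$.
\end{lemma}

\begin{proof}
Suppose that $c$ vanishes on the normalization $X'$ of $X$ in a finite field extension, which we may take to be normal. Then some $F^{r*}(c)$ vanishes on the normalization in the maximal separable subextension. A relation for $F^{r*}(c)$ is also one for $c$, so we may assume that the extension is Galois, with group $G$.

Write a \v{C}ech cocycle for $c$ as $c_{ij}=b_i-b_j$ on $X'$. For $g\in G$ the sections $gb_i-b_i$ glue to a section $w_g\in H^0(X',\shL)$. The $\FF_p$-span $W$ of the $w_g$ is finite and $G$-stable. Hence
$$P(T)=\prod_{w\in W}(T-w)=T^{p^e}+\sum_{i<e}a_iT^{p^i}$$
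is additive and has coefficients $a_i\in H^0(X,\shL^{p^e-p^i})$. The sections $P(b_i)$ are $G$-invariant, so they are defined on $X$. Now $P(c_{ij})=P(b_i)-P(b_j)$ is a relation \eqref{relation}.
\end{proof}

Bhatt \cite{bhatt} showed that the higher cohomology of a semiample sheaf is annihilated by finite covers, and that this can fail for nef sheaves. The next proposition is a counterexample of the same kind, arranged so that one transcendental element suffices. It gives a negative answer to \cite[Problem 4.3]{brenner} over every $k\ne\Fbar$.

\begin{proposition}
\label{curve}
If $k\neq\Fbar$, then there is a smooth projective curve $Y$ over $k$ with an invertible sheaf $\shL$ of degree $0$ and a free class in $H^1(Y,\shL)$.
\end{proposition}

\begin{proof}
Let $C$ be an ordinary curve of genus two over $\Fbar$; the general curve is ordinary \cite{koblitz}. This means that $H^0(C,\shB)=0$ for $\shB=F_*\O_C/\O_C$. Choose an irreducible curve through the origin of the Jacobian of $C$ and embed its function field into $k$. This gives a sheaf $\shL$ of degree $0$ on $Y=C_k$. It has infinite order, since torsion points are defined over $\Fbar$. Hence $H^0(Y,\shL^n)=0$ for $n>0$, and $h^1(Y,\shL)=1$.

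Every $\shL^q$ specializes to $\O_C$, so $H^0(Y,\shB_k\otimes\shL^q)=0$ by semicontinuity. The sequence $0\to\shL^q\to F_*\shL^{pq}\to\shB_k\otimes\shL^q\to0$ shows that the Frobenius is injective on $H^1(Y,\shL^q)$ for all $q$. Since all coefficients $a_i$ in \eqref{relation} vanish, every non-zero class is free.
\end{proof}

Over $\Fbar$ we use Totaro's theorem \cite{totaro}: for every $p$ there is a smooth irreducible curve $C$ on a smooth projective surface $X$ over $\Fbar$ such that $C^2=0$ and $h^0(X,\O(nC))=1$ for all $n\geq0$.

\begin{proposition}
\label{surface}
There is a smooth projective surface $Y$ over $k=\Fbar$ with a nef invertible sheaf $\shL$ and a free class in $H^1(Y,\shL)$.
\end{proposition}

\begin{proof}
Let $C\subset X$ be as above. Choose a separable cover $C_1\to C$ by a smooth projective curve of positive $p$-rank. For instance, map $C$ and an ordinary elliptic curve separably to $\PP^1$ and normalize a component of the fiber product. Lift the minimal polynomial of a primitive element of $k(C_1)/k(C)$ to a monic polynomial over the discrete valuation ring $\O_{X,C}$. Normalize $X$ in the resulting field extension and resolve the singularities. We get $\pi:Y\to X$ such that $C_1$ maps birationally onto a component of the nef divisor $D=\pi^*C$. The Iitaka dimension is invariant under $\pi^*$, so $h^0(Y,\O(nD))=1$. Thus for $n>0$ every section of $\O(nD)$ vanishes on $D$.

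The exact sequence
$$H^1(\O(nD))\to H^1(\O_D(nD))\to H^2(\O((n-1)D))\to H^2(\O(nD))\to0$$
shows that $h^2(\O(nD))$ does not increase with $n$. So it is eventually constant, and then the first map is surjective. Take such an $n>0$ which is divisible by the order of $\O_C(C)$; this order is finite since $k=\Fbar$. Put $\shL=\O(nD)$, so that $\shL|_D\cong\O_D$.

The map $H^1(D,\O_D)\to H^1(C_1,\O_{C_1})$ is surjective, because the underlying map of sheaves on the curve $D$ has a cokernel of finite length. Hence there is a class $c\in H^1(Y,\shL)$ whose image $c_1\in H^1(C_1,\O_{C_1})$ is not annihilated by any power of the Frobenius. A relation \eqref{relation} would restrict to $F^{e*}(c_1)=0$. So $c$ is free.
\end{proof}

\section{Finite covers of a cone over a rational surface}
\label{cone}

The plane cubic $y^2z+xyz=x^3$ has a split node, and its smooth locus, with the flex $(0:1:0)$ as origin, is the group $\GG_m$. Let $a_1,\ldots,a_9$ be distinct monic irreducible polynomials in $\FF_p[t]$, considered as points of this group. Let $Y$ be the blow-up of $\PP^2$ in these points and let $D\subset Y$ be the strict transform of the cubic. Then $\omega_Y\cong\O(-D)$ and $D^2=0$.

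Let $\O(1)$ be a power of an ample sheaf, so high that
$$R=\bigoplus_{m\geq0}H^0(Y,\O(m))$$
is standard-graded and $H^1(Y,\O(m))=0$ for all $m\in\ZZ$. Then $R$ is a three-dimensional normal Cohen-Macaulay domain with an isolated singularity. These data are defined over $\FF_p(t)$, hence over every field $K\supseteq\FF_p(t)$. We shall prove that $R$ is a splinter. Until Theorem \ref{splinter} we work over an algebraically closed field $k\supseteq\FF_p(t)$.

The restriction $\Pic Y\to\Pic D$ is injective. For if the class of degree $d$ with multiplicities $m_i$ restricts trivially, then $3d=\sum m_i$ and $\prod a_i^{m_i}=1$, so all $m_i$ and $d$ are zero. We shall use two consequences: \emph{the sheaf $\shN=\O_D(D)$ has infinite order, and every curve on $Y$ meets $D$.} We also recall that a finite cover of a regular two-dimensional scheme by a normal scheme is flat.

\begin{lemma}
\label{connectedY}
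If $\pi:Y'\to Y$ is a finite cover with $Y'$ normal, then $\pi^{-1}(D)$ is connected.
\end{lemma}

\begin{proof}
Suppose that $\pi^*D=D_1+D_2$ with disjoint non-zero effective Cartier divisors. Then $\O(D_i)|_{D_i}$ is the pull-back of $\shN$, so $D_1^2=D_2^2=D_1\cdot D_2=0$. By the Hodge index theorem $\shM=\O(aD_1-bD_2)$ is numerically trivial for some $a,b>0$. After passing to a power, $\shM$ lies in $P=\Pic^0(Y')_{\rm red}$, and $P$ is an abelian variety because $Y'$ is normal (see \cite{kleiman} for both facts). Restriction to $D_1$, followed by the norm of the finite flat map $D_1\to D$, is a homomorphism of algebraic groups $P\to\Pic^0(D)=\GG_m$. It is trivial since $P$ is complete. But it sends $\shM$ to $\shN^{a\deg(D_1/D)}$, which is not trivial.
\end{proof}

Let $\xi$ be the generic point of $D$ and $V=\widehat{\O}_{Y,\xi}$. The schemes $nD$ have no embedded points. So after choosing a generator $\tau$ of $\O(1)$ at $\xi$ we may consider the space of formal sections
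$$\Lambda_m=\varprojlim_n H^0(nD,\O(m))$$
as a subspace of $V\tau^m$. The next lemma is an instance of the link between connectedness and formal functions studied by B\u{a}descu and Schneider \cite{badescu}.

\begin{lemma}
\label{formal}
If $\sigma\tau^m\in\Lambda_m$ and $\sigma$ is algebraic over $k(Y)$, then $\sigma\tau^m\in R_m$.
\end{lemma}

\begin{proof}
Let $\pi:Y'\to Y$ be the normalization in the field $L=k(Y)(\sigma)\subseteq Q(V)$. Let $\Spec O\subset Y$ be an affine open set which meets $D$, with preimage $\Spec O'$. The completion $\widehat O$ of $O$ along $D$ is a regular subring of $V$, and $L\subseteq Q(\widehat O)$. Hence $O'\subseteq\widehat O$, and we get a homomorphism of $\widehat O$-algebras $\widehat O\otimes_OO'\to\widehat O$. The source is normal by excellence and finite flat over $\widehat O$. So it is a product of finite extension domains of $\widehat O$, and our homomorphism is the projection onto a factor.

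Restricting to $D$ we obtain a section of $\pi^{-1}(D)\to D$ over $D\cap\Spec O$ which is an open and closed immersion. These local sections agree at $\xi$ and therefore glue. By Lemma \ref{connectedY} the scheme $\pi^{-1}(D)$ maps isomorphically onto $D$. Thus the flat map $\pi$ has degree one, and $\sigma\tau^m$ is a rational section of $\O(m)$. It is regular at the points of $D$, since completion is faithfully flat there. Its polar divisor misses $D$ and is therefore empty.
\end{proof}

Finite extensions of $R$ need not be graded, so we have to pass from $Y$ to the cone. Let $A=\prod_{m\ge0}R_m$ be the completion of $R$, with maximal ideal $\fom$. Its punctured spectrum $U$ is regular of dimension two. Let $\rho:U\to Y$ be the natural flat map and let $Z=\rho^{-1}(D)$, a Cartier divisor on $U$. By flat base change
\begin{equation}
\label{basechange}
H^i(U,\rho^*\shF)=\Big(\bigoplus_{m\in\ZZ}H^i(Y,\shF(m))\Big)\otimes_RA
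\end{equation}
for coherent $\shF$. For $i>0$ the direct sum is supported at the vertex and the tensor product does not change it. For a finite extension domain $B$ of $A$ we denote by $U_B$ and $Z_B$ the preimages of $U$ and $Z$ in $\Spec B$.

\begin{proposition}
\label{connectedU}
If $B$ is the normalization of $A$ in a finite separable extension of $Q(A)$, then $Z_B$ is connected.
\end{proposition}

\begin{proof}
The sheaf $\O_{nD}$ is filtered by the sheaves $\shN^{-j}$ of degree $0$, so $H^0(nD,\O(m))=0$ for $m<0$. Hence \eqref{basechange} gives
$$\Gamma(nZ,\O)=\prod_{m\geq0}H^0(nD,\O(m))\,.$$
For $n=1$ this is a domain, so $Z$ is connected. In the limit we get
$$A\subseteq\Lambda:=\varprojlim_n\Gamma(nZ,\O)=\prod_{m\geq0}\Lambda_m\subseteq V[[\tau]]\,.$$
We claim that $A$ is integrally closed in $\Lambda$. Suppose that $s\in\Lambda\setminus A$ is integral over $A$. After subtracting an element of $R$ we may assume that the lowest term $\sigma\tau^m$ of $s$ is not in $R_m$. The terms of lowest order in an integral equation for $s$ give a non-zero polynomial over $k(Y)$ which vanishes at $\sigma$. This contradicts Lemma \ref{formal}.

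Now let $b\in B$ be a primitive element of the field extension. Its minimal polynomial $P\in A[T]$ is its characteristic polynomial for the finite flat map $U_B\to U$. If $Z_B$ is disconnected, then the preimages of the $nZ$ split compatibly into two parts, each finite and flat of constant positive degree over $nZ$. The characteristic polynomials of $b$ on these parts give a factorization $P=P_1P_2$ into monic polynomials of positive degree over $\Lambda$. Their coefficients are integral over $A$, hence they lie in $A$. This is impossible, since $P$ is irreducible.
\end{proof}

\begin{lemma}
\label{meets}
Every non-zero effective divisor on $U$ meets $Z$.
\end{lemma}

\begin{proof}
The blow-up $X$ of $\Spec A$ in $\fom$ is regular, its exceptional divisor is $Y$ with normal sheaf $\O(-1)$, and $\rho$ extends to $X$. Let $\Delta\subset X$ be the preimage of $D$ under this extension. It is a two-dimensional Cohen-Macaulay scheme on which $Y$ cuts out the integral Cartier divisor $D$, and $\Delta\setminus D=Z$.

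Let $\Gamma\subset X$ be the closure of a prime divisor of $U$ which misses $Z$. By properness $C=\Gamma|_Y$ is a non-zero effective divisor on $Y$. The Cartier divisor $\Gamma|_\Delta$ is supported on $D$, and the local ring of $\Delta$ at the generic point of $D$ is a discrete valuation ring. Hence $\Gamma|_\Delta=aD$ for some $a\geq0$. Restricting the associated invertible sheaves to $D$ we get $C\cdot D=-a\deg\O_D(1)$. As $D$ is nef, $a=0$. Then $C$ misses $D$, a contradiction.
\end{proof}

\begin{proposition}
\label{torsor}
A non-trivial $\ZZ/p$-torsor $\widetilde Z\to Z$ stays non-trivial over $Z_B$ for every finite extension domain $B$ of $A$.
\end{proposition}

\begin{proof}
Suppose that there is a $Z$-morphism $s:Z_B\to\widetilde Z$. We may assume that $B$ is the normalization of $A$ in a normal field extension. Passing to the maximal separable subextension changes $Z_B$ by a universal homeomorphism, which does not affect \'etale torsors. So we may assume that the extension is Galois, with group $G$. Since $Z_B$ is connected by Proposition \ref{connectedU}, there is a homomorphism $\chi:G\to\ZZ/p$ with $s\circ g=s+\chi(g)$.

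Assume that $\chi\neq0$ and let $C$ be the ring of invariants of $\ker\chi$ in $B$. If $g$ fixes a geometric point of $Z_B$, then $\chi(g)=0$. So $\ker\chi$ contains all inertia groups over $Z$, and $U_C\to U$ is \'etale over the points of $Z$. The discriminant of this finite flat map thus defines a divisor which misses $Z$. By Lemma \ref{meets} it is empty, so $U_C$ is a connected $\ZZ/p$-torsor over $U$. But $\Gamma(U,\O)=A$ and $H^1(U,\O)=0$ by \eqref{basechange}, so \eqref{as} shows that no such torsor exists.

Therefore $s$ is $G$-invariant. Since $G$ is transitive on the geometric fibers of $Z_B\to Z$, the closed set $s(Z_B)$ meets every geometric fiber of $\widetilde Z\to Z$ in exactly one point. Its $p$ translates form a partition of $\widetilde Z$. So it is also open, and it defines a section of the torsor, a contradiction.
\end{proof}

\begin{theorem}
\label{splinter}
Over every field $K\supseteq\FF_p(t)$ the ring $R$ is a splinter.
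\end{theorem}

\begin{proof}
Splitting can be checked locally and after faithfully flat base change, and regular rings of characteristic $p$ are splinters. So it suffices to show, for $k=\overline K$, that every finite extension $A\subseteq B$ splits. We may assume that $B$ is a domain. By Matlis duality we have to show that $E\to E\otimes_AB$ is injective on the socle of $E$, where
$$E=H^3_\fom(\omega_A)=H^2(U,\O(-Z))=\bigoplus_mH^2(Y,\omega_Y(m))$$
is the injective hull of $k$. The socle is $H^2(Y,\O(-D))$. The \v{C}ech complex of three parameters shows that $E\otimes_AB=H^2(U_B,\O(-Z_B))$.

The normalization sequence of the nodal curve $D$ identifies $H^1(D,\O_D)$ with $k$, compatibly with the Frobenius. Let $\alpha$ be the class corresponding to $1$. By \eqref{as} it comes from a $\ZZ/p$-torsor over $D$. The pull-back $\widetilde Z\to Z$ of this torsor is non-trivial, since $\alpha$ is non-zero in $H^1(Z,\O_Z)$ by \eqref{basechange}. Because $H^1(Y,\O_Y)=0$, the connecting homomorphism of $0\to\O(-D)\to\O_Y\to\O_D\to0$ sends $\alpha$ to a generator of the socle of $E$.

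Suppose that this generator vanishes in $E\otimes_AB$. By the exact sequence
$$H^1(U_B,\O)\lra H^1(Z_B,\O)\lra H^2(U_B,\O(-Z_B))$$
the pull-back of $\alpha$ to $Z_B$ comes from a class in $H^1(U_B,\O)=H^2_\fom(B)$. By Theorem \ref{known}(i) this class vanishes in a finite extension of $B$. So after enlarging $B$ the class $\alpha$ vanishes on $Z_B$, and hence on $W=(Z_B)_{\rm red}$.

The generic points $\fop$ of $W$ are primes of height one, so the rings $B/\fop$ are two-dimensional complete local domains. Therefore $\Gamma(W,\O)$ embeds into the product of their normalizations and is finite over $A$. Now \eqref{as} shows that $\widetilde Z$ is trivial over $W$, and so over $Z_B$. This contradicts Proposition \ref{torsor}.
\end{proof}

\section{Consequences for tight closure and plus closure}
\label{closure}

We begin with the positive result.

\begin{theorem}
\label{dimtwo}
Let $R$ be an excellent domain of characteristic $p$ and of dimension at most two. Suppose that the residue field of every maximal ideal of height two is algebraic over $\FF_p$. Then $N^*_M=N^+_M$ for all finitely generated modules $N\subseteq M$. In particular $I^*=I^+$ for every ideal $I$.
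\end{theorem}

\begin{proof}
We may assume that $N=0$. Let $u\in0^*_M$.

Suppose first that $R$ is a complete normal local domain of dimension two with residue field $\Fbar$ and that $M$ has finite length. By Theorem \ref{finitepd} we may assume, after a finite extension, that $M$ has a resolution $0\to R^r\to R^n\to R^m$. On the punctured spectrum $U$ this is a short exact sequence of free sheaves, and it stays exact under every pull-back. A representative $v\in R^m$ of $u$ yields a class $\delta(v)\in H^1(U,\O)^r$, and $u\in 0^*_M$ gives $zF^{e*}\delta(v)=0$ for some $z\neq0$ and all $e$. Write a component of $\delta(v)$ as a \v{C}ech class $[g/xy]$ with parameters $x,y$. Since $R$ is Cohen-Macaulay, we get $zg^q\in(x^q,y^q)$ for all $q$. Thus $g\in(x,y)^+$ by Theorem \ref{known}(ii). So $\delta(v)$ vanishes on the punctured spectrum of a finite normal extension domain $S$. Then $v$ lifts to a section of $\O^n$ there, that is, to $S^n$. Hence $u\in0^+_M$.

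In the general case we may replace $R$ by its normalization. The vanishing of $u\otimes1\in M\otimes R^+$ can be tested at the maximal ideals of $R$, and the regular case is trivial. So let $R$ be normal and local of dimension two. By Lemma \ref{finitelength} we may assume that $M$ has finite length. The strict henselization $R^{sh}$ is excellent, and its completion $A$ is a normal domain with residue field $\Fbar$. By the first part, $u$ vanishes in $M\otimes_RB$ for a finite extension $B$ of $A$.

By \cite[8.8.2, 8.10.5]{ega} there are a finitely generated $R^{sh}$-subalgebra $A'\subseteq A$ and a finite $A'$-algebra $B'$ such that $\Spec B'\to\Spec A'$ is surjective and $u$ vanishes in $M\otimes_RB'$. Over an excellent henselian local ring, polynomial equations which are solvable in the completion are solvable in the ring \cite{popescu}. So there is an $R^{sh}$-algebra homomorphism $A'\to R^{sh}$.

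Let $S$ be the localization of $R^+$ at a maximal ideal. Monic polynomials over $S$ split into linear factors. So $S$ is strictly henselian and $R\to S$ extends to $R^{sh}$. The finite $S$-algebra $B'\otimes_{A'}S$ has a prime over $0$, and the quotient by this prime is $S$. This gives an $R$-algebra homomorphism $B'\to S$, so $u$ vanishes in $M\otimes_RS$. Since this holds at every maximal ideal of $R^+$, we get $u\in0^+_M$.
\end{proof}

We turn to the counterexamples.

\begin{theorem}
\label{graded}
Let $k$ be an algebraically closed field of characteristic $p$. Put $d=3$ if $k=\Fbar$ and $d=2$ otherwise. Then there is a $d$-dimensional normal standard-graded $k$-domain $R$ with an isolated singularity and a homogeneous $R_+$-primary ideal $I$ such that $I^*\neq I^+$.
\end{theorem}

\begin{proof}
Propositions \ref{curve} and \ref{surface} provide a smooth projective variety $Y$ of dimension $d-1$, a nef invertible sheaf $\shL$ and a free class $c\in H^1(Y,\shL)$. Let $\O(1)$ be a high power of an ample sheaf. Then its section ring $R$ is standard-graded and $\shL(1)$ and $\shL^{-1}(1)$ are very ample. By Fujita's vanishing theorem \cite{fujita} we may also assume that $H^1(Y,\shM(1))=0$ for all nef invertible sheaves $\shM$.

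Choose non-zero sections $w$ of $\shL(1)$ and $s_1,s_2$ of $\shL^{-1}(1)$ such that the divisors of $s_1$ and $s_2$ have no common component. Put $f_i=ws_i\in R_2$. For every $q\geq1$ we have the exact sequence
$$0\lra\shL^q\xrightarrow{(s_2^q,-s_1^q)}\O(q)^2\xrightarrow{(f_1^q,f_2^q)}\O(3q)\,.$$
Take $q=1$. Since $H^1(Y,\O(1))=0$, we have $c=\delta(f)$ for a global section $f\in R_3$ of the image sheaf. Let $0\neq z\in R_1$. Then $zf^q$ lies locally on $Y$ in $(f_1^q,f_2^q)$, and the obstruction to a global representation lies in $H^1(Y,\shL^q(1))=0$. So $f\in(f_1,f_2)^*$.

Suppose that $f\in(f_1,f_2)S$ for a finite normal extension domain $S$. Let $U=\Spec R\setminus\{R_+\}$ and let $U'\subset\Spec S$ be its preimage. The sequence for $q=1$ stays exact on $U'$, since $U'$ is normal and $s_1,s_2$ have no common zero in codimension one. Hence $c$ vanishes on $U'$. By Lemma \ref{converse} the pull-back of $c$ to $U$ satisfies a relation \eqref{relation} in $\bigoplus_mH^1(Y,\shL^{p^e}(m))$. Its component of degree $0$ is a relation for $c$ on $Y$, a contradiction. So $f\notin(f_1,f_2)^+$.

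As $f$ lies in $(f_1,f_2)$ locally on $U$, this non-inclusion persists in the localization at $R_+$. By Lemma \ref{finitelength} we have $f\in I^*\setminus I^+$ for $I=(f_1,f_2)+(R_+)^n$ with $n$ large.
\end{proof}

\begin{theorem}
\label{classification}
For a field $K$ of characteristic $p$ and an integer $d\geq0$ the following are equivalent.
\begin{enumerate}
\item $I^*=I^+$ for every ideal in every $d$-dimensional domain of finite type over $K$.
\item $d\leq1$, or $d=2$ and $K$ is algebraic over $\FF_p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{dimtwo} shows that (ii) implies (i). For the converse take the data $R,I,f,z$ from the proof of Theorem \ref{graded} with $k=\overline K$. They are defined over a finite extension $K'$ of $K$, say $R=R'\otimes_{K'}k$ and $I=I'R$. Then $R'$ is a domain of finite type over $K$. Faithful flatness gives $f\in(I')^*$, and $(R')^+=R^+$ gives $f\notin(I')^+$. All larger dimensions are reached by adjoining variables. This preserves the inclusion in the tight closure. It also preserves the non-inclusion, since the map $R'[T]\to R'$, $T\mapsto 0$, extends to $R'[T]^+\to(R')^+$.
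\end{proof}

\begin{theorem}
\label{notfregular}
Let $K$ be a field of characteristic $p$ which is not algebraic over $\FF_p$. Then the three-dimensional standard-graded $K$-algebra $R$ of Section \ref{cone} is a splinter, and it contains a homogeneous $R_+$-primary ideal $I$ with
$$I=I^+\neq I^*\,.$$
\end{theorem}

\begin{proof}
By Theorem \ref{splinter} it remains to find an ideal which is not tightly closed. Let $J\subset R$ be the prime ideal of $D$. We choose parameters modulo $J$ in the manner of Williams \cite{williams}. Take a homogeneous $a\in J$ which generates $\O(-D)$ at the generic point of $D$, and a homogeneous $x\in(aR:J)\setminus J$ of positive degree. Then take a homogeneous $b\in J$ which generates $\O(-D)$ at the finitely many zeros of $x$ on $D$, and a homogeneous $y\in(bR:J)$ of positive degree which vanishes at none of them. After replacing $x$ and $y$ by powers, a non-zero class in $H^1(D,\O_D)$ can be written as $[g/xy]$, with $g\in R$ homogeneous of degree $\deg x+\deg y$. Put
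$$I=J+(x^3,y^2)\,,\qquad f=gx^2y\,.$$
Since $[f/x^3y^2]=[g/xy]\neq0$, we have $f\notin I$.

Let $\Gamma_q=\bigoplus_mH^0(qD,\O(m))$ and consider the exact sequence
$$0\lra J^{(q)}\lra R\lra\Gamma_q\lra\bigoplus_mH^1(Y,\O(-qD)(m))\,.$$
Up to twists, multiplication by $x^q$ on $\O(-qD)$ factors as
$$\O(-qD)\xrightarrow{(x/a)^q}\O\xrightarrow{a^q}\O(-qD)\,.$$
This shows that $x^qJ^{(q)}\subseteq a^qR\subseteq J^{[q]}$. Since all $H^1(Y,\O(m))$ vanish, it also shows that $x^q\Gamma_q$ lies in the image of $R$. The same holds for $y$.

The sheaf $\O_{qD}(1)$ is filtered by the sheaves $\shN^{-j}(1)$. They have positive degree on a geometrically integral curve of arithmetic genus one, so $H^1(qD,\O(1))=0$. Let $0\neq z\in R_1$. The Koszul sequence of $x^q,y^q$ on $qD$ now yields $zg^q=x^q\gamma_1+y^q\gamma_2$ with $\gamma_i\in\Gamma_q$. Hence
$$z(gxy)^q=x^{2q}(y^q\gamma_1)+y^{2q}(x^q\gamma_2)$$
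in $\Gamma_q$, and therefore $z(gxy)^q\in(x^{2q},y^{2q})+J^{(q)}$ in $R$. Multiplying by $x^q$ we obtain $zf^q\in I^{[q]}$ for all $q$. So $f\in I^*$.
\end{proof}

\begin{corollary}
For every prime $p$ there is a four-dimensional domain of finite type over $\FF_p$ which is a splinter and is not weakly $F$-regular.
\end{corollary}

\begin{proof}
Take $K=\FF_p(t)$ and extend $Y,D,\O(1)$ and the elements of the last proof over $\FF_p[t]_h$ for a suitable $h\neq0$, with $Y$ smooth and projective. The section ring $R'$ of this model is a four-dimensional domain of finite type over $\FF_p$ with generic fiber $R$. The splinter locus of an $F$-finite Noetherian ring is open \cite{dattatucker}, and here it contains the generic fiber. By Chevalley's theorem $R'$ is a splinter after enlarging $h$.

We may further assume that the fibers of $D$ are geometrically integral of arithmetic genus one, that $x,y$ have no common zero on $D$, and that $xJ\subseteq aR'$ and $yJ\subseteq bR'$. We may also assume that all $H^1(Y,\O(m))$ vanish, since by Serre vanishing and duality only finitely many $m$ need to be considered. Then the preceding computation gives $f\in I^*\setminus I$ in $R'$.
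\end{proof}

\begin{remark}
Apply Theorem \ref{splinter} to the section ring of a finite cover $\pi:Y'\to Y$. The degree-zero part of a splitting splits $\O_Y\to\pi_*\O_{Y'}$. So over $\overline{\FF_p(t)}$ the smooth rational surface $Y$ is a splinter, or globally $+$-regular in the terminology of \cite{bmpstww}. By Theorem \ref{notfregular} it is not globally $F$-regular. Its anticanonical divisor is not big.
\end{remark}

Our three-dimensional splinter needs a sheaf of degree $0$ and of infinite order on $D$, and therefore a transcendental element in the base field. We leave the following case open.

\begin{problem}
Is every three-dimensional splinter of finite type over a finite field weakly $F$-regular?
\end{problem}

\end{document}
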